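\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\db}{\bar\partial}
\newcommand{\Jac}{\mathcal J}
\newcommand{\Tr}{\mathcal T}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\bf Harmonic maps of prescribed degree from\\ Riemann surfaces to the two-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study the existence of harmonic maps from a given closed Riemann surface of genus $g\ge2$ to the round two-sphere, in the degrees $|d|\le g-1$ which the Eells--Wood theorem leaves open. We show that every homotopy class contains a harmonic map for an open and dense set of conformal structures, and that in genus two this holds for every conformal structure.
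\end{abstract}

\section{Introduction}

Let $\Sigma$ be a closed Riemann surface of genus $g$ and let $S^2$ be the unit sphere. Maps
\[
u:\Sigma\to S^2
\]
are classified up to homotopy by their degree $d$. In this paper we ask which degrees are represented by harmonic maps when the conformal structure of $\Sigma$ is prescribed.

We begin with the range $|d|\ge g$. Eells and Wood \cite{EW} proved that here every harmonic map is holomorphic or antiholomorphic, so that the question belongs to the theory of algebraic curves. In particular, no torus carries a harmonic map of degree one.

Now let $g\ge2$ and $0<|d|\le g-1$. The infimum of the energy is $4\pi|d|$, and only holomorphic or antiholomorphic maps attain it. Such maps never exist for $|d|=1$, and on a general surface they do not exist for $|d|<(g+2)/2$. Lemaire \cite{Le} showed that for each $g$ and $d$ in this range \emph{some} surface of genus $g$, chosen to have many symmetries, carries a non-minimizing harmonic map of degree $d$. Whether a \emph{given} surface does so is the part of the existence problem that these two papers left open; see \cite{EL1}, \cite{EL2} for the background. To our knowledge, existence was not known for all surfaces, or even for a dense set of them, already when $g=2$ and $d=1$.

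Our construction is related to the work of Zhu \cite{Zh} on degenerating surfaces. For a harmonic map on a cylinder $[0,T]\times S^1$, he observed that
\begin{equation}\label{alpha}
\alpha=\int_{\{x\}\times S^1}\big(|u_x|^2-|u_y|^2-2i\,u_x\cdot u_y\big)\,dy
\end{equation}
does not depend on $x$, and that the energy equals $\frac12|\Re\alpha|\,T$ up to an error controlled by the angular energy $\int|u_y|^2$. Necks which run along a geodesic, as in Parker's example \cite{Pa}, have $\alpha\ne0$ and are the obstruction to compactness.

We use maps resembling such necks to construct solutions. Let $\eta$ be a holomorphic one-form whose real part has periods in $4\pi\Z$. Then $\Sigma$ is a union of flat cylinders, and winding each of them along a great circle gives a harmonic map $u_0$ of degree zero with Hopf differential $\eta^2$. We attach a holomorphic bubble to $u_0$ at $d$ double zeros of $\eta$. There can be at most $g-1$ double zeros, which matches the Eells--Wood bound.

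The main difficulty is that $u_0$ must have large energy, so its Jacobi operator has many eigenvalues near zero. We apply a conservation law, analogous to the one behind \eqref{alpha}, to Jacobi fields with poles at the bubble points. It shows that stretching the circumferences of the cylinders changes the second variation by a multiple of the renormalized angular energy. We prove that this quantity is positive, so that a small stretch removes all degeneracy. This gives

\begin{theorem}\label{thm1}
Let $g\ge2$, $0<|d|\le g-1$ and $\Lambda>0$. There is an open and dense subset of the moduli space $\mathcal M_g$ such that every surface in it carries a harmonic map to $S^2$ of degree $d$ and energy greater than $\Lambda$, which is neither holomorphic nor antiholomorphic. Consequently:
\begin{itemize}
\item[(1)] for $\Sigma$ in an open and dense subset of $\mathcal M_g$, every homotopy class of maps $\Sigma\to S^2$ contains a harmonic map;
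\item[(2)] for $\Sigma$ in a residual subset of $\mathcal M_g$, every class with $|d|\le g-1$ contains harmonic maps of arbitrarily large energy.
\end{itemize}
\end{theorem}

In the presence of a hyperelliptic involution, the same bubbles can be used in a minimization argument, and no genericity is needed for the top degree.

\begin{theorem}\label{thm2}
Every hyperelliptic surface of genus $g\ge2$ carries a non-holomorphic harmonic map to $S^2$ of degree $g-1$ and energy less than $4\pi(g+1)$. In particular, on every Riemann surface of genus two, every homotopy class of maps to $S^2$ contains a harmonic map.
\end{theorem}

Thus the problem is settled completely in genus two and generically in every genus. For $g\ge3$ we do not decide whether the exceptional set in Theorem \ref{thm1}(1) contains surfaces on which a degree $|d|\le g-1$ is missing.

Several of our tools come from elsewhere. The first order system of Sect.~2 is a version, with branch points, of the spinor representation of constant mean curvature surfaces \cite{KS}, \cite{Fr}. Ammann \cite{Am} obtained such surfaces, and hence harmonic Gauss maps, from extremal Dirac eigenvalues; see also \cite{KMP}, \cite{Ma}. In that approach the degree depends on the zeros of the spinor, which are not prescribed. For obstructions to attaching bubbles we refer to Rupflin \cite{Ru}. The proof of Proposition \ref{pro3.1} is a crossing form argument in the sense of \cite{RS}. The use of symmetry goes back to Lemaire \cite{Le}, and the lowering of energy by inserting a bubble to Brezis--Coron \cite{BC} and Jost \cite{Jo}.

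The paper is arranged as follows. Sect.~2 collects preliminary material. Sect.~3 treats Jacobi fields along geodesic maps. Theorems \ref{thm1} and \ref{thm2} are proved in Sects.~4 and 5.

\section{Preliminaries}

We identify $S^2$ with $\C P^1$, with affine coordinate $v$ and metric $4\rho(v)|dv|^2$, where $\rho(v)=(1+|v|^2)^{-2}$. Let $E(u)=\frac12\int|du|^2$. In a local coordinate $z$ on $\Sigma$, with Lebesgue measure $dA$,
\begin{equation}\label{F}
F(u):=E(u)-4\pi\deg u=8\int_\Sigma\rho(v)\,|v_{\bar z}|^2\,dA .
\end{equation}
Put $k=\rho(v)\overline{v_{\bar z}}$. The map $u$ is harmonic if and only if
\begin{equation}\label{harm}
k_{\bar z}=-2(1+|v|^2)\,\bar v\,|k|^2 .
\end{equation}
Composition with a reflection of $S^2$ reverses the degree, so we only consider $d\ge0$. We need the following known facts.

\begin{theorem}\label{known}
Let $\Sigma$ have genus $g\ge2$.
\begin{itemize}
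\item[(1)] {\rm\cite{EW}} If $u$ is harmonic of degree $d$ and not holomorphic, then $\db u$ has exactly $2g-2-2d$ zeros, counted with their orders of vanishing.
\item[(2)] {\rm\cite{ACGH}} There are holomorphic maps $\Sigma\to S^2$ of every degree $d\ge g+1$. There is one of degree $g$ if $g=2$ or if $\Sigma$ is not hyperelliptic.
\item[(3)] {\rm\cite{SU}} Fix a conformal metric on $\Sigma$ and put $E_\nu(u)=\frac12\int((1+|du|^2)^\nu-1)$. For $\nu>1$ close to $1$, critical points $u_\nu$ of $E_\nu$ are smooth. If $E_\nu(u_\nu)$ is bounded as $\nu\to1$, then a subsequence converges in $C^1_{loc}$, away from finitely many points, to a smooth harmonic map $\Sigma\to S^2$.
\end{itemize}
\end{theorem}

\begin{lemma}\label{theta}
The surfaces which carry a holomorphic one-form with $g-1$ distinct double zeros are dense in $\mathcal M_g$.
\end{lemma}

\begin{proof}
Every surface has an odd theta characteristic \cite{Mu}, hence a non-zero holomorphic one-form all of whose zeros have even order. Pairs $(\Sigma,\eta)$ with $n$ distinct zeros of given orders form a complex orbifold of dimension $2g+n-1$ \cite{Ve}, \cite{KZ}. Modulo scaling, the dimension is less than $3g-3$ when $n<g-1$. These strata therefore project to a null set in $\mathcal M_g$.
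\end{proof}

\noindent{\bf A first order system.} Let $L$ be a complex line bundle over $\Sigma$ with a connection $\nabla$. Let $\Psi=(\Psi_1,\Psi_2)$ be a section of $L\otimes\C^2$, and let $\xi$ be a $(1,0)$-form with values in $L^{-2}$. Write $J(\Psi_1,\Psi_2)=(-\Psi_2,\Psi_1)$, and regard $|\Psi|^2=\Psi_1\bar\Psi_1+\Psi_2\bar\Psi_2$ as a section of $L\otimes\bar L$. Define
\begin{equation}\label{system}
\mathcal E_1=(\nabla\Psi)^{0,1}-\bar\xi\,|\Psi|^2J\bar\Psi,\qquad \mathcal E_2=d^\nabla\xi .
\end{equation}
No metric enters these expressions. The equations $\mathcal E_1=\mathcal E_2=0$ are invariant under $SU(2)$ acting on $\C^2$, and under $(\Psi,\xi)\mapsto(c\Psi,c^{-2}\xi)$ for $c\in\C^*$.

\begin{lemma}\label{spinor}
If $\mathcal E_1=\mathcal E_2=0$ and $\Psi$ has no zeros, then $u=[\Psi]:\Sigma\to\C P^1$ is harmonic and $\deg u=\deg L$.
\end{lemma}

\begin{proof}
The pull-back of the tautological bundle is $L^{-1}$, which gives the degree. Take a local frame of $L$ in which $\nabla^{0,1}=\db$; then $\xi$ is holomorphic. By $SU(2)$-invariance we may assume $\Psi_1\ne0$. For $v=\Psi_2/\Psi_1$ we find $v_{\bar z}=\bar\xi|\Psi|^4/\Psi_1^2$, that is, $k=\xi\Psi_1^2$. Hence
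\[
k_{\bar z}=-2|\xi|^2|\Psi|^2\Psi_1\bar\Psi_2=-2(1+|v|^2)\bar v|k|^2,
\]
which is \eqref{harm}.
\end{proof}

The system remains regular at the zeros of $\Psi$. A bubble will form when a simple zero of $\Psi$ is perturbed away, so no singular gluing is required.

\begin{lemma}\label{noether}
For all $\nabla,\Psi,\xi$ and all $X\in\mathfrak{su}(2)$,
\begin{equation}\label{noe}
\Im\int_\Sigma\Big(2\det(\mathcal E_1,X\Psi)\wedge\xi+\det(\Psi,X\Psi)\,\mathcal E_2\Big)=0 .
\end{equation}
\end{lemma}

\begin{proof}
Since $X$ is trace-free, $\nabla\det(\Psi,X\Psi)=2\det(\nabla\Psi,X\Psi)$. So the exterior derivative of the one-form $\det(\Psi,X\Psi)\xi$ is the integrand in \eqref{noe} plus
\[
2|\Psi|^2\det(J\bar\Psi,X\Psi)\,\bar\xi\wedge\xi .
\]
This term is real, because $\det(J\bar\Psi,X\Psi)=-\bar\Psi^{\,t}X\Psi$ and $\bar\xi\wedge\xi$ are both imaginary. Now apply Stokes' theorem.
\end{proof}

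\section{Jacobi fields along geodesic maps}

In this section we prove that geodesic maps become non-degenerate after a small stretch.

\begin{definition}
A holomorphic one-form $\eta$ on $\Sigma$ is \emph{admissible} if its zero set $Z$ consists of $g-1$ double zeros and the periods of $\Re\eta$ lie in $4\pi\Z$.
\end{definition}

Fix such a form. Choose $f:\Sigma\to\R/4\pi\Z$ with $df=\Re\eta$, and put
\[
e=e(f)=\big(\cos\tfrac f2,\ \sin\tfrac f2\big),\qquad u_0=[e].
\]
The harmonic map $u_0$ runs along a great circle, with arc length $f$. Away from $Z$ we write $\eta=d\zeta$ with $\zeta=x+iy$. The vector fields $\partial_x,\partial_y$ are globally defined on $\Sigma\setminus Z$, and $\Delta=\partial_x^2+\partial_y^2$.

Near $p\in Z$ we choose a coordinate $z$ with $\zeta=z^3$, and write $\zeta=re^{i\theta}$ with $\theta\in\R/6\pi\Z$. Thus $\{r\le R\}$ is a flat cone of angle $6\pi$. We call $\eta$ \emph{$R$-wide} if these cones are embedded and pairwise disjoint.

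An infinitesimal variation $[e+\beta Je]$ of $u_0$, with $\beta=\varphi+i\psi$, is a Jacobi field if
\begin{equation}\label{jacobi}
\Delta\varphi=0,\qquad \Delta\psi+\psi=0 .
\end{equation}

\begin{definition}
For $P\subset Z$, let $\Jac_P(\eta)$ be the space of smooth functions $\beta:\Sigma\setminus P\to\C$ which solve \eqref{jacobi} on $\Sigma\setminus Z$ and which near each $p\in P$ have the form
\begin{equation}\label{pole}
\beta=\frac{\lambda_p}{z}+b(z),\qquad \lambda_p\in\C,\quad b\text{ smooth},\quad b_{\bar z}(p)=0 .
\end{equation}
\end{definition}

Rotations of $S^2$ give the subspace
\[
\Tr=\operatorname{span}_\R\{1,\ i\cos f,\ i\sin f\}\subset\Jac_P(\eta).
\]
Its elements have vanishing differential on $Z$.

Let $\Sigma_\varepsilon$ be the complement of the cones $\{r<\varepsilon\}$. We define the \emph{renormalized angular energy} of $\beta\in\Jac_P(\eta)$ by
\begin{equation}\label{ang}
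\Theta(\beta)=\lim_{\varepsilon\to0}\Big(\int_{\Sigma_\varepsilon}|\beta_y|^2\,dx\,dy-\pi\varepsilon^{-2/3}\sum_{p\in P}|\lambda_p|^2\Big).
\end{equation}
The limit exists by the next lemma. Fix a cut-off function $\vartheta$, supported in the cones and equal to $1$ near $Z$. With $y=\Im z^3$ in the cones, put
\[
\gamma=\Im\eta-d(\vartheta y).
\]
This is a closed one-form which vanishes near $Z$.

\begin{lemma}\label{flux}
Let $\beta\in\Jac_P(\eta)$. The one-form
\[
\Omega=\big(|\beta_x|^2-|\beta_y|^2-\psi^2\big)\,dx+2\,\beta_x\cdot\beta_y\,dy
\]
is closed on $\Sigma\setminus Z$, and
\[
\int_\Sigma\Omega\wedge\gamma=-2\,\Theta(\beta).
\]
\end{lemma}

\begin{proof}
By \eqref{jacobi},
\[
d\Omega=2\big(\varphi_y\Delta\varphi+\psi_y(\Delta\psi+\psi)\big)\,dx\wedge dy=0 .
\]
This is the counterpart of the conservation of \eqref{alpha}. Indeed,
\[
\Omega=\Re\big(4\beta_\zeta\overline{\beta_{\bar\zeta}}\,d\zeta\big)-\psi^2dx,
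\]
and the first term is the Hopf differential of $\beta$ divided by $\eta$.

Near $p\in P$, \eqref{pole} gives $\beta_\zeta=O(r^{-4/3})$, $\beta_{\bar\zeta}=O(r^{-1/3})$ and $\psi=O(r^{-1/3})$. Near the other zeros, $|\nabla\beta|=O(r^{-2/3})$. In both cases $\Omega=O(r^{-5/3})$. By Stokes' theorem,
\[
\Big|\int_{\Sigma_\varepsilon}\Omega\wedge d(\vartheta y)\Big|=\Big|\int_{\partial\Sigma_\varepsilon}y\,\Omega\Big|=O(\varepsilon^{1/3}).
\]
Again by \eqref{jacobi},
\[
\Omega\wedge dy=\big(\tfrac12\Delta|\beta|^2-2|\beta_y|^2\big)\,dx\wedge dy .
\]
The mean of $|\beta|^2$ over the circle $|z|=t$ is $|\lambda_p|^2t^{-2}$ plus a smooth even function of $t$, where $\lambda_p=0$ for $p\notin P$. Taking $t=\varepsilon^{1/3}$, the divergence theorem gives
\[
\int_{\Sigma_\varepsilon}\tfrac12\Delta|\beta|^2\,dx\,dy=2\pi\varepsilon^{-2/3}\sum_{p\in P}|\lambda_p|^2+o(1).
\]
The last three displays prove the lemma.
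\end{proof}

Because of the subtraction in \eqref{ang}, the sign of $\Theta$ is not evident. It is restored by the slow decay of solutions of the Helmholtz equation.

\begin{lemma}\label{positive}
There is a universal constant $R_0>1$ such that, if $\eta$ is $R_0$-wide, then $\Theta(\beta)>0$ for all $P\subset Z$ and all $\beta\in\Jac_P(\eta)\setminus\Tr$.
\end{lemma}

\begin{proof}
Fix $p\in P$ and put $c=-i\lambda_p/3$, so that
\[
\beta_y=c\,r^{-4/3}e^{-4i\theta/3}+O(r^{-2/3}).
\]
Let $v_1(r)$ and $v_2(r)$ be the means over $\theta$ of $\varphi_ye^{4i\theta/3}$ and $\psi_ye^{4i\theta/3}$. Since $\varphi_y$ and $\psi_y$ are real, Bessel's inequality gives
\begin{equation}\label{bessel}
\int_0^{6\pi}|\beta_y|^2\,d\theta\ge12\pi\big(|v_1|^2+|v_2|^2\big).
\end{equation}
The pair $(\varphi_y,\psi_y)$ also solves \eqref{jacobi}. Hence
\[
v_1=\tfrac c2\,r^{-4/3}+c_1r^{4/3},\qquad v_2=\tfrac c{2i}\,V_-(r)+c_2V_+(r),
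\]
where $V_\pm=r^{\pm4/3}(1+O(r^2))$ are the normalized Bessel functions of order $\pm\frac43$.

Below, $C$ and $c_0$ are positive universal constants. Integrating, and completing the square in $c_1$, we get
\begin{align*}
\int_\varepsilon^1|v_1|^2r\,dr&\ge\tfrac38|c|^2\varepsilon^{-2/3}-C|c|^2+o(1),\\
\int_\varepsilon^1|v_2|^2r\,dr&\ge\tfrac38|c|^2\varepsilon^{-2/3}-C\big(|c|^2+|c_2|^2\big)+o(1).
\end{align*}
For $r\ge1$ we have
\[
r^{1/2}v_2=A_+e^{ir}+A_-e^{-ir}+O\big((|A_+|+|A_-|)/r\big),
\]
and $(c,c_2)\mapsto(A_+,A_-)$ is a fixed linear isomorphism. So for large $R$,
\[
\int_1^R|v_2|^2r\,dr\ge c_0R\,\big(|c|^2+|c_2|^2\big).
\]
Note that $12\pi\cdot\frac34|c|^2=\pi|\lambda_p|^2$. With \eqref{bessel} we conclude that, for a universal $R_0$,
\[
\int_{\{\varepsilon<r<R_0\}}|\beta_y|^2-\pi\varepsilon^{-2/3}|\lambda_p|^2\ge|\lambda_p|^2+o(1).
\]

Thus $\Theta(\beta)\ge\sum|\lambda_p|^2$. If $\Theta(\beta)=0$, then all $\lambda_p$ vanish, and \eqref{ang} gives $\beta_y\equiv0$. By \eqref{jacobi}, the functions $\varphi_x$ and $(\psi_x+i\psi)e^{-if}$ are then constant on the connected set $\Sigma\setminus Z$. The first constant is zero, because $\Re\eta$ is not exact. Hence $\beta\in\Tr$.
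\end{proof}

For small $\tau\in\R$, the closed form
\[
\eta_\tau=\eta+i\tau\gamma
\]
is holomorphic for a unique complex structure, which agrees with the given one near $Z$. It is admissible and has the same function $f$, hence the same space $\Tr$. Its imaginary periods are those of $\eta$ multiplied by $1+\tau$.

\begin{proposition}\label{pro3.1}
Let $\eta$ be admissible and $R_0$-wide. Then $\Jac_P(\eta_\tau)=\Tr$ for all $P\subset Z$ and all sufficiently small $\tau\ne0$.
\end{proposition}

\begin{proof}
Otherwise there are $P$, non-zero $\tau_n\to0$ and $\beta_n\in\Jac_P(\eta_{\tau_n})\setminus\Tr$. Write
\[
\beta_n=\sum_{p\in P}\lambda_{n,p}\,\vartheta_p/z+b_n,
\]
where $\vartheta_p$ is a cut-off function at $p$ and $b_n$ is smooth on $\Sigma$. We may assume that $b_n\perp\Tr$ in $L^2$ and that $\sum|\lambda_{n,p}|+\|b_n\|_{L^2}=1$.

In the coordinate $z$, the potential in \eqref{jacobi} is $9|z|^4$, and $|z|^4/z$ is smooth. So $b_n$ solves an elliptic system on $\Sigma$ whose coefficients and right-hand side are bounded in every $C^l$. After passing to a subsequence, $b_n$ converges smoothly and $\beta_n\to\beta\in\Jac_P(\eta)\setminus\Tr$.

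For functions of the form \eqref{pole}, consider the symmetric form
\[
B_\tau(\beta,\beta')=\int_\Sigma\Big(4\Re\big(\beta_{\bar\zeta}\,\overline{\beta'_{\bar\zeta}}\big)-\psi\psi'\Big)\,dx\,dy,
\]
computed in the flat coordinates of $\eta_\tau$. It is finite, since $\db\beta$ and $\db\beta'$ are smooth across $P$. It vanishes if one of its arguments belongs to $\Jac_P(\eta_\tau)$. To see this, integrate by parts: the boundary term on $|z|=t$ is $O(t)$, because $\beta_{\bar z}=O(t)$ and $\beta'=O(t^{-1})$. Therefore
\[
(B_{\tau_n}-B_0)(\beta_n,\beta)=0 .
\]
The integrand here is supported in $\operatorname{supp}\gamma$. Dividing by $\tau_n$ and passing to the limit, we obtain $\dot B(\beta,\beta)=0$, where $\dot B=\partial_\tau B_\tau|_{\tau=0}$.

The integrand of $B_\tau(\beta,\beta)$ is $(|\nabla\beta|^2-\psi^2)\,dx\wedge dy-2\,d\varphi\wedge d\psi$, and the last term does not depend on $\tau$. Write $\gamma=\gamma_1dx+\gamma_2dy$. The coordinate vector fields and the area form of $\eta_\tau$ are
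\[
\partial_x-\frac{\tau\gamma_1}{1+\tau\gamma_2}\,\partial_y,\qquad\frac1{1+\tau\gamma_2}\,\partial_y,\qquad(1+\tau\gamma_2)\,dx\wedge dy .
\]
Hence
\[
\dot B(\beta,\beta)=\int_\Sigma\Big(\gamma_2\big(|\beta_x|^2-|\beta_y|^2-\psi^2\big)-2\gamma_1\,\beta_x\cdot\beta_y\Big)\,dx\,dy=\int_\Sigma\Omega\wedge\gamma .
\]
By Lemmas \ref{flux} and \ref{positive} this is negative, a contradiction.
\end{proof}

\section{Harmonic maps from generic surfaces}

We now deform the conformal structure of a non-degenerate geodesic map and show that bubbles open up.

Fix a closed disc $U\subset\Sigma\setminus Z$. A holomorphic quadratic differential is determined by its restriction to $U$. So there is a complex space $M$ of smooth Beltrami differentials supported in $U$, of dimension $3g-3$, whose pairing with holomorphic quadratic differentials is non-degenerate. The complex structures $j_\mu$, for small $\mu\in M$, form a chart of Teichm\"uller space around $\Sigma$.

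\begin{proposition}\label{pro4.1}
Let $\eta$ be admissible, and let $P\subset Z$ consist of $d\ge1$ points. Assume that $\Jac_P(\eta)=\Jac_\emptyset(\eta)=\Tr$. Then there are a neighbourhood $M'$ of $0$ in $M$ and a $C^1$ submersion $\lambda=(\lambda_p):M'\to\C^P$ with $\lambda(0)=0$ and the following property. Whenever all $\lambda_p(\mu)$ are non-zero, there is a harmonic map $u_\mu:(\Sigma,j_\mu)\to S^2$ of degree $d$. Moreover, $u_\mu\to u_0$ in $C^1_{loc}(\Sigma\setminus P)$ as $\mu\to0$.
\end{proposition}

\begin{proof}
Let $L=\mathcal O(P)$, with its canonical section $s$. Choose a connection $\nabla^0$ which induces the holomorphic structure of $L$ and for which $s$ is parallel near $U$. Put
\[
\Psi_0=s\,e,\qquad \xi_0=\frac{\eta}{4s^2}.
\]
The form $\xi_0$ is holomorphic and vanishes exactly on $Z\setminus P$. Since $\db e=\frac14\bar\eta\,Je$, the triple $(\nabla^0,\Psi_0,\xi_0)$ solves $\mathcal E_1=\mathcal E_2=0$.

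We use connections $\nabla=\nabla^0+a$, where $a$ lies in the $g$-dimensional space of $j_0$-antiholomorphic one-forms. Identify the forms of type $(1,0)$ and $(0,1)$ for $j_\mu$ with those for $j_0$ by projection. Then \eqref{system}, computed for $j_\mu$, is a smooth map
\[
\mathcal E(\mu,\mathbf x)=(\mathcal E_1,\mathcal E_2),\qquad\mathbf x=(a,\Psi,\xi),
\]
where $\Psi,\xi$ are of class $C^{2,1/2}$ and the values are of class $C^{1,1/2}$. Its zeros are smooth by elliptic regularity.

Let $\mathcal L$ be the derivative of $\mathcal E$ in $\mathbf x$ at $\mu=0$ and $\mathbf x_0=(0,\Psi_0,\xi_0)$. Up to compact terms, $\mathcal L$ is the sum of the $\db$-operators of $L\otimes\C^2$ and $K_\Sigma\otimes L^{-2}$, with $g$ additional complex variables. By Riemann--Roch, its real index is
\[
2\big(2(d+1-g)+(g-1-2d)+g\big)=2 .
\]

\medskip
\noindent\emph{Step 1. The kernel of $\mathcal L$ has dimension $5$.}
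Write a variation as
\[
\dot a,\qquad\dot\Psi=s\,(h\,e+\beta Je),\qquad\dot\xi=\chi\,\xi_0 ,
\]
with complex functions $h,\beta,\chi$ on $\Sigma\setminus Z$. The linearized equations are
\begin{equation}\label{lin}
\db h+\dot a=\tfrac14(\beta-\bar\beta)\,\bar\eta,\qquad
\db\beta=\tfrac14(\bar\chi+2\bar h)\,\bar\eta,\qquad
\db\chi=2\dot a .
\end{equation}
For $q=\chi+2h$ they give $\beta_{\bar\zeta}=\bar q/4$ and $q_{\bar\zeta}=i\psi$. Hence $\Delta\beta=-i\psi$, which is \eqref{jacobi}.

The function $\beta$ is smooth on $\Sigma\setminus P$. Near $p\in P$, the functions $zh$, $z\beta$ and $\chi$ are smooth. So $\beta_{\bar z}=\frac34\bar z^2(\bar\chi+2\bar h)$ extends smoothly and vanishes at $p$. If $\lambda_p=(z\beta)(p)$, then $\beta-\lambda_p/z$ is bounded and has smooth $\bar z$-derivative, hence is smooth. Thus \eqref{pole} holds, and $\beta\in\Jac_P(\eta)=\Tr$.

The variation $\dot\Psi=X\Psi_0$, for $X\in\mathfrak{su}(2)$, lies in the kernel and has $\beta=\det(e,Xe)$. This formula defines an isomorphism $\mathfrak{su}(2)\to\Tr$. After subtracting such a variation we may assume $\beta=0$. Then $h=-\chi/2$. As $h$ is smooth off $P$ and $\chi$ is smooth near $P$, the function $h$ is smooth on $\Sigma$. Now $\db h=-\dot a$ forces $\dot a=0$ and $h$ constant. So the kernel is $\mathfrak{su}(2)\oplus\C$.

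\medskip
\noindent\emph{Step 2. The solution persists.}
By Step 1, the cokernel of $\mathcal L$ has dimension $3$. Let $n_X(\mu,\mathbf x)$ be the real linear functional of $(\mathcal E_1,\mathcal E_2)$ given by the left side of \eqref{noe}. By Lemma \ref{noether},
\begin{equation}\label{nX}
n_X(\mu,\mathbf x)\big(\mathcal E(\mu,\mathbf x)\big)=0
\end{equation}
for all $\mu$ and $\mathbf x$. Differentiation shows that $n_X(0,\mathbf x_0)$ annihilates the range of $\mathcal L$. It is non-zero for $X\ne0$, since $\det(e,Xe)\not\equiv0$. Hence these functionals pair non-degenerately with a complement $N$ of the range.

Take $\mathbf x-\mathbf x_0$ in a closed complement of $\ker\mathcal L$. The implicit function theorem yields a smooth map $\mathbf x(\mu)=(a_\mu,\Psi_\mu,\xi_\mu)$ with $\mathbf x(0)=\mathbf x_0$ and $\mathcal E(\mu,\mathbf x(\mu))\in N$. For small $\mu$, the pairing of $n_X(\mu,\mathbf x(\mu))$ with $N$ is still non-degenerate. So \eqref{nX} gives $\mathcal E(\mu,\mathbf x(\mu))=0$.

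Near $p\in P$, take the frame of $L$ in which $s=z$, and write $\Psi_\mu=A_\mu e+B_\mu Je$. Then $A_0=z$ and $B_0=0$. For small $\mu$, the function $A_\mu$ has a unique zero $z_p(\mu)$ near $p$. Define
\[
\lambda_p(\mu)=B_\mu\big(z_p(\mu)\big).
\]
If all these numbers are non-zero, then $\Psi_\mu$ has no zeros, and $u_\mu=[\Psi_\mu]$ is harmonic of degree $d$ by Lemma \ref{spinor}. The convergence to $u_0$ is clear. It remains to show that $D\lambda(0)$ is surjective.

\medskip
\noindent\emph{Step 3. The variation of the geodesic map.}
Let $f_\mu:\Sigma\to\R/4\pi\Z$ be the $j_\mu$-harmonic map which is homotopic to $f$ and agrees with $f$ at a fixed point. Let $\dot f$ be its derivative at $0$ in a direction $\mu\in M$. We claim that
\[
S:M\to\bigoplus_{p\in P}T_p^*\Sigma,\qquad S\mu=\big(d\dot f(p)\big)_{p\in P},
\]
is surjective.

Differentiating the equation for $f_\mu$ gives, for all smooth real functions $\phi$,
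\begin{equation}\label{fdot}
\int_\Sigma\langle d\dot f,d\phi\rangle=8\Re\int_U\mu\,f_\zeta\,\phi_\zeta\,dx\,dy .
\end{equation}
Let $Y_p\in T_p\Sigma$, $p\in P$, be vectors which are not all zero. The distribution $w\mapsto\sum_p dw(Y_p)$ annihilates constants, so it is minus the Laplacian of a real distribution $\phi$. This $\phi$ is harmonic off $P$, and $\partial\phi$ is a non-zero meromorphic form with at most double poles on $P$. By \eqref{fdot},
\[
\sum_{p\in P}d\dot f(Y_p)=8\Re\int_U\mu\,f_\zeta\,\phi_\zeta\,dx\,dy .
\]
Since $\eta$ has double zeros on $P$, the product $\partial f\,\partial\phi=\frac12\eta\,\partial\phi$ is a non-zero \emph{holomorphic} quadratic differential. By the choice of $M$, the right side is non-zero for some $\mu\in M$. This proves the claim.

\medskip
\noindent\emph{Step 4. $D\lambda(0)$ is surjective.}
Let $\mu\in\ker D\lambda(0)$, and write the derivative of $\Psi_\mu$ in this direction as $s(he+\beta Je)$. Away from $U$, the derivative of $\mathbf x(\mu)$ solves \eqref{lin}. As in Step 1, $\beta$ has the form \eqref{pole} near each $p\in P$. The coefficient of the pole is $\dot B(p)=D\lambda_p(0)\mu=0$. Hence $\beta$ is smooth on $\Sigma$, and $\db\beta=0$ on $P$.

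Let $\eta_\mu$ be the $j_\mu$-holomorphic form with real part $df_\mu$. On $\Sigma\setminus P$, the triples
\[
\big(0,\ s\,e(f_\mu),\ \eta_\mu/4s^2\big)
\]
are a second family of zeros of $\mathcal E(\mu,\cdot)$ through $\mathbf x_0$. The $\beta$-component of their derivative is $\dot f/2$. The difference of the two derivatives solves \eqref{lin} on all of $\Sigma\setminus Z$. Therefore
\[
\beta-\dot f/2\in\Jac_\emptyset(\eta)=\Tr .
\]
Elements of $\Tr$ have vanishing differential on $P$, so $\db\dot f=0$ on $P$. As $\dot f$ is real, $S\mu=0$.

Thus $\ker D\lambda(0)\subset\ker S$. By Step 3, $D\lambda(0)$ has real rank at least $2d$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{thm1}.}
Let $1\le d\le g-1$, and let $\mathcal U\subset\mathcal M_g$ be open and non-empty. By Lemma \ref{theta}, some surface in $\mathcal U$ carries a holomorphic form $\eta$ with $g-1$ double zeros.

Every class in $H^1(\Sigma,\R)$ has a closed representative which vanishes near $Z$. By adding a small form of this kind to $\Re\eta$, we make the periods of $\Re\eta$ rational. The new form is holomorphic for a complex structure which is still in $\mathcal U$, and it has the same zeros.

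Next we multiply $\eta$ by $4\pi m$, for a large and sufficiently divisible integer $m$. It becomes admissible and $R_0$-wide, with $E(u_0)>\Lambda$. By Proposition \ref{pro3.1}, after replacing $\eta$ by $\eta_\tau$ for a small $\tau\ne0$, we have $\Jac_P(\eta)=\Tr$ for all $P\subset Z$. The surface is still in $\mathcal U$, and still $E(u_0)>\Lambda$.

Now apply Proposition \ref{pro4.1} to a set $P$ of $d$ zeros. The parameters $\mu$ for which all $\lambda_p(\mu)$ are non-zero form an open set with $0$ in its closure. For small $\mu$ in this set, $u_\mu$ is $C^1$-close to $u_0$ on a large compact subset of $\Sigma\setminus P$. So $E(u_\mu)>\Lambda$, and $u_\mu$ is not conformal. We have found a non-empty open subset of $\mathcal U$ on which the required map exists. This proves the first assertion.

For (1), intersect the open and dense sets obtained for $d=1,\dots,g-1$, remove the hyperelliptic locus if $g\ge3$, and use Theorem \ref{known}(2). For (2), intersect these sets over all $\Lambda\in\mathbb N$. In degree zero, every surface carries geodesic maps $[e(f)]$ of arbitrarily large energy. \hfill$\square$

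\section{Harmonic maps from hyperelliptic surfaces}

Let $\Sigma$ be hyperelliptic, with involution $\iota$, and let $W$ be the set of its $2g+2$ fixed points. We call $u:\Sigma\to\C\cup\{\infty\}$ \emph{odd} if $u\circ\iota=-u$. An odd map takes the value $0$ or $\infty$ at each point of $W$. Let $n(u)$ be the number of points of $W$ which are mapped to $\infty$. Then
\begin{equation}\label{parity}
\deg u\equiv n(u)\pmod 2 .
\end{equation}
Indeed, after a small odd perturbation $\infty$ is a regular value, and its preimages outside $W$ come in pairs. The same argument applies to odd maps from $S^2$ with the involution $z\mapsto-z$.

For $0\le d\le g-1$, let $\mathcal C_d$ be the set of smooth odd maps with
\[
\deg u=d,\qquad d+2\le n(u)\le2g-d .
\]
This set is invariant under $u\mapsto1/u$. It contains no holomorphic map: a non-constant one has $n(u)\le d$, and a constant one has $n(u)\in\{0,2g+2\}$. We will minimize the functional $F$ of \eqref{F} over $\mathcal C_{g-1}$.

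\begin{lemma}\label{flip}
Let $u$ be smooth and odd, and let $w\in W$ with $u(w)=0$. For each $\delta>0$ there is a smooth odd map $u'$ with
\[
\deg u'=\deg u+1,\qquad u'(w)=\infty,\qquad F(u')<F(u)+\delta,
\]
which agrees with $u$ on $W\setminus\{w\}$. If $u$ is harmonic and $\db u(w)\ne0$, one can achieve $F(u')<F(u)$.
\end{lemma}

\begin{proof}
Take a coordinate $z$ at $w$ with $z\circ\iota=-z$. Let $\vartheta$ be a radial cut-off function, equal to $1$ near $w$ and supported where $u=v(z)$ is finite. For $\lambda\ne0$, the map
\[
u_\lambda=v+\lambda\vartheta/z
\]
is smooth and odd, and has degree $\deg u+1$. Its $\bar z$-derivative is bounded, $\rho$ has bounded gradient, and $1/z$ is integrable. So, by dominated convergence in \eqref{F}, $F(u_\lambda)$ tends to $F(u)$ and is differentiable at $\lambda=0$.

If $u$ is harmonic, then \eqref{harm} shows that the first order term is
\[
16\Re\int_{\{z\ne0\}}\partial_{\bar z}\big(k\,\lambda\vartheta/z\big)\,dA=-16\pi\Re\big(\lambda\,k(w)\big).
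\]
When $k(w)\ne0$, this is negative for a suitable argument of $\lambda$.
\end{proof}

\begin{lemma}\label{raise}
Let $u\in\mathcal C_d$ with $d\le g-2$. Then $\inf_{\mathcal C_{d+1}}F\le F(u)$. If $u$ is harmonic, the inequality is strict.
\end{lemma}

\begin{proof}
Replacing $u$ by $1/u$ if necessary, assume that $n(u)\le g+1$. Then $n(u)<2g-d$, and \eqref{parity} gives $n(u)\le2g-d-2$. So Lemma \ref{flip}, applied at any of the at least $g+1$ points of $W$ where $u=0$, produces maps in $\mathcal C_{d+1}$.

Suppose that $u$ is harmonic. It is not holomorphic, and since it is odd, $\db u$ vanishes to even order at each point of $W$. By Theorem \ref{known}(1), $\db u$ vanishes at no more than $g-1$ points of $W$. So the point in Lemma \ref{flip} can be chosen with $\db u(w)\ne0$.
\end{proof}

\begin{proposition}\label{strict}
$\inf_{\mathcal C_{g-1}}F<8\pi$.
\end{proposition}

\begin{proof}
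The test maps have $g$ holomorphic bubbles and one antiholomorphic bubble. Write $\Sigma$ as
\[
Y^2=X\,q_1(X)\,q_2(X),
\]
with monic polynomials $q_1,q_2$ of degree $g$. Let $w_0\in W$ be the point over $X=\infty$, with local coordinate $t=X^{-1/2}$. The forms $\varpi_l=q_l\,dX/2Y$, $l=1,2$, are odd under $\iota$ and holomorphic away from $w_0$. For a suitable sign of $t$, they equal $-t^{-2}(1+O(t^2))\,dt$ near $w_0$. Put $|\varpi|^2=\frac i2\varpi\wedge\bar\varpi$ and
\[
H_l=\lim_{r\to0}\Big(\int_{\Sigma\setminus\{|t|<r\}}|\varpi_l|^2-\frac\pi{r^2}\Big)
=\frac12\lim_{R\to\infty}\int_{\{|X|<R\}}\Big(\frac{|q_l|^2}{|q_1q_2|}-1\Big)\frac{dA}{|X|}.
\]
These limits exist, because the term of order $|X|^{-1}$ in $|q_1/q_2|$ has mean zero on circles. Moreover,
\[
H_1+H_2=\frac12\int_\C\Big(\Big|\frac{q_1}{q_2}\Big|+\Big|\frac{q_2}{q_1}\Big|-2\Big)\frac{dA}{|X|}>0 .
\]
So we may assume that $H:=H_1>0$. Write $\varpi=\varpi_1$, and let $W_1\subset W$ be the set of the $g$ points over the roots of $q_1$. Then $\varpi$ vanishes on $W_1$.

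Choose an odd coordinate $z$ at $w_0$ with $\varpi=d(1/z)$, and let $D_r=\{|z|<r\}$. Since $1/z=1/t+O(t)$ is a Laurent series in $t$, the image of $\{|t|=r\}$ under $1/z$ encloses the area $\pi r^{-2}+O(r^2)$. Hence
\[
\int_{\Sigma\setminus D_r}|\varpi|^2=\pi r^{-2}+H+o(1).
\]

The holomorphic one-forms on $\Sigma$ are $p(X)\,dX/Y$ with $\deg p\le g-1$, so no non-zero one vanishes on $W_1$. By Serre duality, $H^1(\Sigma,\mathcal O(W_1))=0$. Subtracting a cut-off of $1/\bar z$ and solving a $\db$-equation in $\mathcal O(W_1)$, we find a function $V$ with the following properties:
\begin{itemize}
\item $V$ is smooth and $\db V=\bar\varpi$ on $\Sigma\setminus(W_1\cup\{w_0\})$;
\item near each point of $W_1$, $V$ is a smooth function plus a simple holomorphic pole, whose coefficient may vanish;
\item near $w_0$, $V=1/\bar z+h(z)$ with $h$ holomorphic.
\end{itemize}
After averaging, $V$ is odd, so that $h(z)=cz+O(z^3)$. The form $V\varpi$ is smooth across $W_1$, and $d(V\varpi)=2i|\varpi|^2$. Stokes' theorem on $\Sigma\setminus D_r$ gives
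\[
\int_{\Sigma\setminus D_r}|\varpi|^2=\pi r^{-2}+\pi c .
\]
Thus $H=\pi c$.

Consider the smooth odd maps $v=\varepsilon V$. The form $\rho(v)(|v_z|^2-|v_{\bar z}|^2)\,dA$ has the primitive $\frac12\Im(\bar v\,dv)/(1+|v|^2)$ away from the poles of $v$. Hence
\[
8\int_{D_r}\rho(v)|v_{\bar z}|^2\,dA=8\pi+8\int_{D_r}\rho(v)|v_z|^2\,dA-4\int_{\partial D_r}\frac{\Im(\bar v\,dv)}{1+|v|^2}.
\]
By dominated convergence, $F(\varepsilon V)=8\pi+8Q\varepsilon^2+o(\varepsilon^2)$, where
\[
Q=\int_{\Sigma\setminus D_r}|\varpi|^2+\int_{D_r}|h'|^2\,dA-\frac12\Im\int_{\partial D_r}\bar V\,dV
\]
for every small $r$. Now
\[
\int_{\partial D_r}\bar V\,dV=2\pi i\big(r^{-2}+2\Re c\big)+o(1).
\]
Letting $r\to0$, we find $Q=H-2\pi c=-H<0$. So $F(\varepsilon V)<8\pi$ for small $\varepsilon$.

At those points of $W_1$ where $V$ has no pole, we apply Lemma \ref{flip} with a small $\delta$. The resulting map has degree $g-1$, is equal to $\infty$ at exactly $g+1$ points of $W$, and has $F<8\pi$.
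\end{proof}

\noindent\emph{Proof of Theorem \ref{thm2}.}
Let $m=\inf_{\mathcal C_{g-1}}F<8\pi$, and fix an $\iota$-invariant conformal metric. For $\nu>1$, minimize $E_\nu$ among odd $W^{1,2\nu}$ maps with degree $g-1$ and $n=g+1$. Within the odd maps, these conditions are open and closed under uniform convergence. So a minimizer $u_\nu$ exists, and it is a critical point of $E_\nu$ by symmetric criticality \cite{Pl}. Comparison with smooth maps gives
\[
\limsup_{\nu\to1}E(u_\nu)\le\limsup_{\nu\to1}E_\nu(u_\nu)\le m+4\pi(g-1).
\]
By Theorem \ref{known}(3), a subsequence converges in $C^1_{loc}$, away from a finite set $\mathcal S$, to a smooth odd harmonic map $u$. We may assume that $W\subset\mathcal S$ and that $u_\nu|_W$ does not depend on $\nu$. Let $d=\deg u$.

For $x\in\mathcal S$, take a small disc $D$ about $x$, invariant under $\iota$ if $x\in W$. Join $u_\nu|_{\partial D}$ to $u|_{\partial D}$ by short geodesics. Together with $u_\nu|_D$ and $u|_D$, this defines a map $S^2\to S^2$. Its degree $k_x$ satisfies
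\[
4\pi k_x=\int_Du_\nu^*\mathrm{vol}-\int_Du^*\mathrm{vol}+o(1).
\]
Along a subsequence, $k_x$ is independent of $\nu$, and it does not depend on the size of $D$. Since energy dominates area, shrinking the discs gives
\begin{equation}\label{split}
d+\sum_xk_x=g-1,\qquad E(u)+4\pi\sum_x|k_x|\le m+4\pi(g-1).
\end{equation}
As $E(u)\ge4\pi|d|$ and $m<8\pi$, it follows that
\[
(|d|-d)+\sum_x\big(|k_x|-k_x\big)<2 .
\]
Each term is an even non-negative integer. Hence $d\ge0$ and all $k_x\ge0$, and \eqref{split} yields $F(u)\le m$.

If $w\in W$ and $u(w)\ne u_\nu(w)$, then $k_w$ is odd, by \eqref{parity} for the glued map. So there are at most $\sum_xk_x=g-1-d$ such points. Therefore $d+2\le n(u)\le2g-d$, that is, $u\in\mathcal C_d$.

If $d<g-1$, repeated use of Lemma \ref{raise} gives
\[
m\le\inf_{\mathcal C_{d+1}}F<F(u)\le m,
\]
which is impossible. Thus $u\in\mathcal C_{g-1}$. It is harmonic and not holomorphic, and $E(u)\le m+4\pi(g-1)<4\pi(g+1)$.

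Every surface of genus two is hyperelliptic. On such a surface we have just obtained the degrees $\pm1$. Degree zero is represented by constants, and the degrees $|d|\ge2$ by Theorem \ref{known}(2). \hfill$\square$

\begin{remark}
Proposition \ref{pro3.1} gives no lower bound for the inverse of the linearized operator, and hence none for the size of the neighbourhoods in Proposition \ref{pro4.1}. This is why Theorem \ref{thm1} yields an open and dense set. We do not claim that this set has full measure.
\end{remark}

\end{document}
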